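\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\p}{\mathbb P}
\newcommand{\eps}{\varepsilon}\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}\newcommand{\cS}{\mathcal S}
\newcommand{\B}{\mathsf B}\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{A limit law for the chemical distance in long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider long-range percolation on $\Z^d$, $d\ge2$, in which nearest neighbours are always joined and distant vertices $x,y$ are joined with probability asymptotic to $\beta|x-y|^{-s}$. For $2d<s<2d+\eps_0(d)$ and every $\beta>0$ we determine the random second-order term in the shape theorem. In every direction in which the limit shape has positive curvature, the centred chemical distance divided by $n^{(d+1)/(2s-3d+1)}$ converges in distribution. Up to an explicit factor, the limit depends only on $d$ and $s$, and it is not Gaussian. We also prove that the limit shape is $C^{1,1}$, so that the limit law holds for almost every outer normal.
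\end{abstract}

\section{Introduction}

Let $d\ge2$, and let $J:\Z^d\setminus\{0\}\to[0,\infty)$ be a kernel that is invariant under the symmetries of the lattice and satisfies
\begin{equation}\label{eq:J}
J(x)=\beta|x|^{-s}\bigl(1+O(|x|^{-1})\bigr)
\end{equation}
for some $\beta>0$. Join all nearest neighbours in $\Z^d$, and join every other pair $\{x,y\}$ independently with probability $1-e^{-J(x-y)}$. The \textbf{chemical distance} $D$ is the graph distance, extended to $\R^d$ by rounding. Its growth depends on $s$.
\begin{itemize}
\item For $d<s<2d$ it is polylogarithmic \cite{Bis}.
\item For $s=2d$ it is a sublinear power \cite{DS,B1}. Ding, Fan and Huang \cite{DFH} proved convergence to a random metric.
\item For $s>2d$ it is linear. Berger \cite{Be} proved that $\liminf_{x\to\infty}D(0,x)/|x|>0$ almost surely. Hence $\mu(x)=\lim_nD(0,nx)/n$ is a deterministic norm, whose unit ball is the \textbf{limit shape}.
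\end{itemize}
B\"aumler \cite{B2} proved the shape theorem for $s>2d$ in the whole supercritical phase, without forcing nearest-neighbour edges, by comparison with a truncated kernel. The truncation problem has since been solved in general \cite{HST,Mo}. The next question is the behaviour of $D(0,nv)-n\mu(v)$. For $d\ge2$ and $s>2d$ we know of no earlier limit law for this quantity. We prove one when $s$ is close to $2d$.

\subsection{Main results}

A unit vector $v$ is \textbf{curved} if $\mu$ has a second-order Taylor expansion at $v$ and the restriction $H_v$ of its Hessian to $\nabla\mu(v)^\perp$ is positive definite. For such $v$ put
\[
\chi=\frac{d+1}{2s-3d+1},\qquad
a_n=\left(\frac{\beta\,\mu(v)\,|\nabla\mu(v)|^{s-d-1}}{\sqrt{\det H_v}}\right)^{\frac2{2s-3d+1}}n^\chi .
\]

\begin{theorem}\label{th:law}
For every $d\ge2$ there is $\eps_0>0$ such that for each $s\in(2d,2d+\eps_0)$ there is a real random variable $Z_{d,s}$ with the following property. For every kernel as in \eqref{eq:J} and every curved $v$,
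\[
\frac{D(0,nv)-n\mu(v)}{a_n}\longrightarrow Z_{d,s}\quad\text{in distribution.}
\]
There is $c>0$ such that $\p(Z_{d,s}>u)\le e^{-cu}$ and $\p(Z_{d,s}<-u)\ge cu^{-(2s-3d+1)/2}$ for large $u$.
\end{theorem}

The next theorem provides the curved directions, so no unproved property of the limit shape is assumed.

\begin{theorem}\label{th:reg}
For $s\in(2d,2d+\eps_0)$ and every kernel as in \eqref{eq:J}, the gradient of $\mu$ exists and is Lipschitz on the unit sphere. The curved directions have positive measure. For almost every unit vector $u$, the point of the limit shape with outer normal $u$ lies in a curved direction.
\end{theorem}

In fact the whole field of distances converges. Identify $\R^{d-1}$ isometrically with $\nabla\mu(v)^\perp$. For $\bp=(\tau,\zeta)$ and $\bp'=(\tau',\zeta')$ in $\R\times\R^{d-1}$ with $\tau<\tau'$, define
\begin{equation}\label{eq:field}
\Psi_n\bp=n\tau v+\sqrt{na_n}\,H_v^{-1/2}\zeta,\qquad
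\cT^n(\bp,\bp')=\frac{D(\Psi_n\bp,\Psi_n\bp')-n(\tau'-\tau)\mu(v)}{a_n}.
\end{equation}

\begin{theorem}\label{th:field}
Let $s\in(2d,2d+\eps_0)$. For all kernels, curved directions and $n$, the fields $\cT^n$ can be constructed from one Poisson process so that each $\cT^n(\bp,\bp')$ converges in probability. The limit does not depend on the kernel or on the direction.
\end{theorem}

The exponent comes from a Flory argument, as in Biroli, Bouchaud and Potters \cite{BBP}. A detour of width $\sqrt{na}$ costs $a$, and the resulting tube contains an edge of length $a$ when $n(na)^{(d-1)/2}a^{d-s}\asymp1$. Limit laws are known for heavy-tailed last passage percolation when the largest weights carry the whole passage time \cite{HM}; see \cite{GGN,BSV} for the growth rate in the borderline case. They are also known for long-range first-passage percolation in $d=1$ \cite{CD}.

Two further difficulties arise here. The edges shorter than $n^\chi$ contribute much more than $n^\chi$, and one has to show that the limit forgets their details. Moreover, the lattice has no symmetry that changes a direction slightly. Even differentiability of a lattice limit shape was obtained only recently, for the planar exponential model \cite{OA}.

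We lay several rotated lattices under one Poisson process of long edges and compare their metrics. Evaluating one geodesic in transformed environments is the idea of Bakhtin and Dow \cite{BD} for continuum models. On a lattice it leaves an error of order one per step. We show that this error decays polynomially in the scale, at a rate that stays positive as $s\downarrow2d$. For this we force geodesics through favourable regions to improve a comparison constant, a strategy of Gwynne and Miller \cite{GM} and of \cite{DFH}, with roots in \cite{BK}.

The constant $\eps_0$ is not explicit. We do not prove that every direction is curved, and we do not treat models with closed nearest-neighbour edges.

\subsection{Organization}

Section \ref{sec:trunc} estimates truncated distances without any information on the curvature. Section \ref{sec:comp} states the two main tools, Propositions \ref{pr:pers} and \ref{pr:impr}. Given these, we prove Theorem \ref{th:reg} in Section \ref{sec:reg}, and Theorems \ref{th:law} and \ref{th:field} in Section \ref{sec:law}. The two propositions are proved in Section \ref{sec:props}.

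\subsection{Notation}

Put $\eps=s-2d$ and $\kappa=2d/(d+1)$. \emph{The constants $c,C$, and those in $\asymp$, depend only on $d$.} We assume finitely many times that $\eps$ is small compared with them. Constants $c_J,C_J$ may depend on the kernel, and in Section \ref{sec:law} on $v$. All scales $\ell$ are large, depending on the kernel. Let $m=\mu(e_1)\le1$. We work with $T=D/m$ and from now on write $\mu$ for $\mu/m$. This does not change \eqref{eq:field}, and by symmetry $\mu\asymp|\cdot|$.

Extend $J$ to a density that is constant on the unit cube around each lattice point. Monotone rearrangement along each ray, starting from infinity and followed by rounding, gives an odd map $\psi:\R^d\to\Z^d$ that pushes $\beta|z|^{-s}dz$ forward to $J$ away from $0$. By \eqref{eq:J}, $|\psi(z)-z|\le C_J$. Let $\Pi$ be a Poisson process with intensity $\frac\beta2|z|^{-s}dx\,dz$. We call $(x,z)\in\Pi$ an edge of \textbf{length} $|z|$ with \textbf{ports} $x$ and $x+\psi(z)$. Joining the rounded ports, and all nearest neighbours, produces our graph.

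The graph of \textbf{level} $\ell$ keeps the edges of length at most $\ell$. Write $T_\ell$ for its metric, $\bar T_\ell(x)=\E T_\ell(0,x)$, and $\mu_\ell$ for its time constant. Subadditivity gives $\mu_\ell\le\bar T_\ell$ on $\Z^d$ and $\mu_\ell\downarrow\mu$. Rounding errors are absorbed without comment.

Paths need not be self-avoiding, and $T(\gamma)$ is the cost of the path $\gamma$. Deleting its edges longer than $\ell$ leaves its \textbf{$\ell$-stretches}, whose endpoints we record as ports. For $\rho\in\R^d$ let $T^\rho(p,p')=T(p,p')-\rho\cdot(p'-p)$. We use the Mecke formula and the Poincar\'e inequality for Poisson processes \cite{LP}. We also use the BK inequality in functional form \cite{GR}: the expected maximum of a product of nonnegative path functionals over edge-disjoint open paths is at most the product of the expected maxima.

\section{Distances in the truncated model}\label{sec:trunc}

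\subsection{Convex geometry}

Let $\nu\asymp|\cdot|$ be a norm with dual unit ball $K$. For $\rho$ in the interior of $K$ put $\cE_\rho(y)=\nu(y)-\rho\cdot y$ and $P_\rho=\{\cE_\rho\le1\}=(K-\rho)^\circ$. For $0<t\le c$ let
\[
F_tK=\{\rho:|P_\rho|\le t^{-d}\},\qquad\nu^t(x)=\max_{\rho\in F_tK}\rho\cdot x,\qquad g_t=\nu-\nu^t .
\]
The sets $F_tK$ are the Santal\'o regions of Meyer and Werner \cite{MW}. The map $F_t$ makes sense for all convex sets, is monotone, and commutes with volume-preserving affine maps. The function $|P_\rho|^{-1/d}=(\frac1d\int_{S^{d-1}}\cE_\rho^{-d})^{-1/d}$ is concave in $\rho$. Hence $F_tK$ is convex and $g_t$ is convex in $t$.

The \textbf{frame} of $(x,t)$ consists of a maximizer $\rho$ for $\nu^t(x)$, of $\cE=\cE_\rho$ and $P=P_\rho$, of the centroid $\bar y$ of $P$, and of the box $\B$ below. Note that $|P|=t^{-d}$ and $g_t\le\cE$, with equality at $x$. Define the tube
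\[
I(x,h)=\{y:\nu(y)+\nu(x-y)\le\nu(x)+h\}.
\]

\begin{lemma}\label{le:geo}
\begin{enumerate}
\item[(a)] $\bar y$ is a positive multiple of $x$, $\cE(\bar y)\asymp1$ and $c/t\le|\bar y|\asymp\diam P\le Ct^{-d}$. In particular $ct^d|x|\le g_t(x)\le Ct|x|$. There is a centred parallelepiped $\B$ with $\bar y+\B\subset P\subset C\B$.
\item[(b)] With $g=g_t(x)$ we have $|I(x,g)|\ge c(g/t)^d$, and $|I(x,h)|\le C(h/t)^d(g/h+g/|x|)$ for $h\ge g$.
\item[(c)] $\lambda g_t\le g_{\lambda t}\le C\lambda^dg_t$ for $\lambda\ge1$.
\item[(d)] $g_t\asymp1$ on $\bar y+\B/2$, and $|\{y\in P:g_t(y)\le\iota\}|\le C\iota^{1/d}|P|$.
\item[(e)] If $\bar t^\kappa=\sum_it_i^\kappa$, then $F_{C\bar t}K\subset F_{t_j}\cdots F_{t_1}K\subset F_{c\bar t}K$.
\item[(f)] If $F_tK\subset K'\subset K$, then the functions $g_t$ of $K$ and of $K'$ are comparable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The gradient of $|P_\rho|=\frac1{d!}\int e^{-\cE_\rho}$ is $(d+1)|P_\rho|\bar y$, which gives the first claim. The centroid satisfies $\bar y-P\subset d(P-\bar y)$. With John's theorem this gives $\B$. It also gives $\cE((d+1)\bar y-y)\le d$ for $y\in P$, so $2\nu(y)=\cE(y)+\cE(-y)\le C(1+|\bar y|)$. The bounds on $|\bar y|$ follow because $P$ has volume $t^{-d}$ and contains a ball of radius $c$. If $(2d+1)\bar y\in P$, we get $\cE(-\bar y)\le1$ and $\nu(\bar y)\le1$, which is false. Thus $\cE(\bar y)\asymp1$.

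(b) Write $x=\lambda\bar y$, so that $\lambda\asymp g$. Then $\frac12(x+\lambda\B)\subset I(x,\lambda)$, and convexity gives the lower bound. For the upper bound, note that $I(x,h)+[0,(h/g-1)x]\subset2hP$ and $\diam I(x,h)\le C(|x|+h)$. Now use that for convex $I$
\begin{equation}\label{eq:sweep}
|I+[0,y]|\ge|I|\,(1+|y|/\diam I).
\end{equation}

(c) The lower bound is convexity in $t$. For the upper bound, compare the two estimates in (b) for $I(x,g_{\lambda t}(x))$.

(d) If $y+\eta\B\subset P$, then $\frac12(y+\eta\B)\subset I(y,1)$. So $g_t(y)\ge c\eta^d$ by (b), provided $|y|\ge1$. The inclusion holds on $(1-\eta)P+\eta\bar y$, which misses a fraction at most $d\eta$ of $P$. The points with $|y|\le1$ and $g_t(y)\le\iota$ form a fraction at most $C\iota$ by (a).

(e) Let $\omega_d$ be the volume of the unit ball. The map $F_t$ sends a ball of radius $R$ to a ball of radius $R'$, where $R'^2=R^2(1-(\omega_d^{1/d}t/R)^\kappa)$. Hence $R'^\kappa\ge R^\kappa-Ct^\kappa$. By John's theorem, $K$ contains an ellipsoid centred at $\rho$ of volume $c/|P_\rho|$. This proves the first inclusion.

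For the second, choose $y_1,\dots,y_d\in P_\rho$ with maximal determinant. They show that, after a volume-preserving affine map, $K\subset\R_+^d$ and $\rho=h\mathbf 1$ with $h\le C|P_\rho|^{-1/d}$. Let $H_R=\{\xi\in\R^d_+:\prod\xi_i\ge R^d\}$. The polar of $H_{1-\eta}-\mathbf1$ is
\[
\Bigl\{-z:\ z\in\R_+^d,\ \sum z_i-d(1-\eta)\prod z_i^{1/d}\le1\Bigr\}.
\]
It contains $-r(\mathbf1+\zeta)$ for $0\le r\le c/\eta$, $\zeta\perp\mathbf1$ and $|\zeta|\le c\sqrt\eta$, so its volume is at least $c\eta^{-(d+1)/2}$. By scaling and invariance under diagonal maps, $F_tH_R\subset H_{R'}$ with $R'^\kappa=R^\kappa+ct^\kappa$. Iterate from $R=0$.

(f) We have $g'_t\le g_{Ct}$ by (e), and $g'_{2t}\ge\nu^t-\nu^{2t}\ge g_t$. Apply (c).
\end{proof}

Part (e) reflects that $F_t$ resembles a step of the affine normal flow; compare \cite{CS}.

\subsection{Statement of the estimates}

Let $t_\ell=C_*(\beta\ell^{-\eps})^{1/d}$, with $C_*=C_*(d)$ chosen below. Let $G_\ell$ be the function $g_{t_\ell}$ of the norm $\mu_\ell$, and put $N_\ell(x)=G_\ell(x)/\ell$. By Lemma \ref{le:geo}(b), when $N_\ell(x)\asymp1$ the tube $I(x,\ell)$ contains about one edge of length $\ell$.

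\begin{proposition}\label{pr:trunc}
The following hold for large $\ell$ and $u\ge0$.
\begin{enumerate}
\item[(i)] $\p(T_\ell(0,x)<\mu_\ell(x)-G_\ell(x)-u\ell)\le Ce^{-cu}$ for all $x$.
\item[(ii)] $\p(T_\ell(0,x)>\mu_\ell(x)+CG_\ell(x)+u\ell)\le Ce^{-cu}$ for $|x|\le\ell^{1.1}$. For each $\eta>0$, eventually $\bar T_\ell\le\mu_\ell+\eta G_\ell+C_\eta\ell$.
\item[(iii)] Let $\ell\le L\le\infty$ and $\bar t^\kappa=\int_\ell^{2L}t_r^\kappa\,dr/r$. The functions $g_{\bar t}$ of $\mu_\ell$ and $\mu_L$ are comparable, and $\mu_\ell-\mu_L\le Cg_{\bar t}$. If $L\ge C\ell$, then also $\mu_\ell-\mu_L\ge cg_{\bar t}$.
\item[(iv)] If $|x|=|y|$, $R\ge1$ and $\mu_\ell(x)+\mu_\ell(y)-\mu_\ell(x+y)\le RG_\ell(x)$, then $G_\ell(y)\ge cR^{-3d}G_\ell(x)$.
\end{enumerate}
\end{proposition}

By the first part of (iii), for $\Lambda=L/\ell\ge2$,
\begin{equation}\label{eq:levels}
\mu_\ell-\mu_L+G_L\le C(\log\Lambda)^dG_\ell,\qquad
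\mu_\ell-\mu_L+G_\ell\le C(\log\Lambda)^d\Lambda^\eps G_L .
\end{equation}
Call a pair $(p,p')$ \textbf{$\ell$-clean} if no path between its points of cost at most $T_\ell(p,p')+\ell$ uses an edge longer than $\ell$.

\begin{corollary}\label{co:use}
\begin{enumerate}
\item[(a)] $\p((p,p+x)\text{ is not $\ell$-clean})\le CN_\ell(x)+C_Jt_\ell$.
\item[(b)] There is $W=W(d)$ with $\p(T_{W\ell}(0,x)=T_\ell(0,x))\le Ce^{-cN_\ell(x)}$ for $|x|\le\ell^{1.1}$.
\item[(c)] Let $\ell\log^2\ell\le r\le\ell^{1.1}$ and $|p-p'|\le r$. Outside probability $Ce^{-cr/\ell}$, we have $T_\ell(p,p')\le Cr$, and every level-$\ell$ path from $p$ of cost $O(r)$ stays within distance $O(r)$ of $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Assume $N_\ell(x)\le1$. Suppose the longest edge of an offending path has length in $(L/2,L]$, where $L=2^j\ell$. Use the frame of $(x,2t_L)$ for $\mu_L$, in which $G_L\le\cE/2$. By (i), (ii) and \eqref{eq:levels}, an edge at a point outside $p+I(x,uL)$ lies on such a path with probability at most $Ce^{-cu}$. The Mecke formula and Lemma \ref{le:geo}(b) bound the expected number of these edges by $C(N_L(x)+t_L)$. Sum over $j$.

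(b) By (iii) and Lemma \ref{le:geo}(c), $\mu_\ell-\mu_{W\ell}\ge c(\log W)^{1/\kappa}(G_\ell+G_{W\ell})$. Take $W$ large and apply (i) and (ii).

(c) Use (ii), and (i) with a union bound over lattice points.
\end{proof}

\subsection{Proof of Proposition \ref{pr:trunc}}

Let $V(\gamma)$ be the sum of the squared lengths of the steps of $\gamma$. Define
\[
Z_\ell(x;\tau,r)=\E\max_\gamma\exp\Bigl(-\frac{T(\gamma)-V(\gamma)/r}{\tau}\Bigr),
\]
where $\gamma$ runs over the self-avoiding level-$\ell$ paths from $0$ to $x$.

\paragraph{Step 1: Adding edges.}
Suppose that $Z_\ell(x;\tau,r)\le2e^{-\nu(x)/\tau}$ for a norm $\nu\le C|\cdot|$. Let $L\le\min(\tau,r)$ and $t^d\ge C\beta\ell^{d-s}\tau^d$. Then
\begin{equation}\label{eq:add}
Z_L(x;\tau,r)\le4e^{-\nu^t(x)/\tau}.
\end{equation}
Indeed, cut a path at its edges longer than $\ell$. For $\rho\in F_tK$, the BK inequality bounds $e^{\rho\cdot x/\tau}Z_L$ by $2\sum_k\bigl(C\beta\ell^{d-s}\sum_ye^{-\cE_\rho(y)/\tau}\bigr)^k$, and the inner sum is at most $C\tau^dt^{-d}$.

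\paragraph{Step 2: Concentration.}
Suppose that $Z_\ell(x;\tau,r)\le4e^{-\nu(x)/\tau}$, where $0\le\nu\le\mu_\ell$ and $r\ge\ell$. Let $\theta\le1/2$, $r'=4r/\theta$ and $\tau'=C_1r'$, and assume $\tau'\ge4\theta\tau$. We claim that for a suitable $C_1(d)$
\begin{equation}\label{eq:conc}
Z_\ell(x;\tau',r')\le2\exp\Bigl(-\frac{(1-\theta)\bar T_\ell(x)+\theta\nu(x)-C_J\ell^{-1/2}|x|}{\tau'}\Bigr).
\end{equation}

Call a vertex $y$ \emph{slow} if $T_\ell(y,y')>C|y-y'|+\ell^{1/5}$ for some $y'$ within distance $2\ell$. Since $\mu(e_1)=1$, there are fixed $\ell_0,n_0$ with $\bar T_{\ell_0}(n_0e_i)\le2n_0$. Concatenating these bounded, finitely dependent passage times gives $\p(y\text{ slow})\le e^{-c_J\ell^{1/5}}$. Slowness has range of dependence $C\ell^2$. It follows that
\begin{equation}\label{eq:slow}
\E\sup_\gamma\bigl[C_J\ell\,\#\{\text{slow vertices of }\gamma\}-\ell^{-1/2}\#\{\text{steps of }\gamma\}\bigr]\le1,
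\end{equation}
where $\gamma$ runs over all self-avoiding sequences from $0$ with steps at most $2\ell$. To see this, keep a fraction $\ell^{-C}$ of the slow vertices that are $C\ell^2$-separated, say $y_1,\dots,y_k$, and put $y_0=0$. The bracket is at most $\ell^C(k-\ell^{-C'}\sum|y_i-y_{i-1}|)$. The expected sum of $\exp(k-\ell^{-C'}\sum|y_i-y_{i-1}|)$ over all nonempty separated slow sequences is superpolynomially small.

Let $Q$ be a law on the edge configurations in a large box, with relative entropy $H$ with respect to $\p$. Marton's inequality \cite{Ma}, \cite[Theorem 1]{Sa} gives a coupling of $\omega\sim Q$ and $\omega'\sim\p$ with $\E\sum_e\p(\omega_e\ne\omega'_e\mid\omega)^2\le2H$. The same holds with $\omega\sim\p$ and $\omega'\sim Q$. Given a path $\gamma$ in $\omega$, bypass in $\omega'$ its edges that are missing there. Cauchy--Schwarz and \eqref{eq:slow} give
\[
\bar T_\ell(x)\le(1+\ell^{-1/2})\E_QT(\gamma)+C\sqrt{H\,\E_Q[V(\gamma)+\ell^{2/5}T(\gamma)]}+1 .
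\]
The square-root term is at most $\frac\theta{2r}\E_Q[V+\ell^{2/5}T]+CrH/\theta$. By the Gibbs variational principle, the hypothesis says that $\E_Q[T-V/r]+\tau H\ge\nu(x)-\tau\log4$. Combine the two inequalities with weights $1-\theta$ and $\theta$, and use the variational principle again. This proves \eqref{eq:conc}.

\paragraph{Step 3: Proof of (i) and of the first part of (iii).}
Say that $(\ell,t)$ holds if $Z_\ell(x;C_1\ell,\ell)\le4\exp(-\mu_\ell^t(x)/C_1\ell)$ for all $x$. Apply \eqref{eq:conc} with $\theta=4/W_0$, and then \eqref{eq:add}. By Lemma \ref{le:geo}(c),(e), for $\ell^{-1/(4d)}\le t\le c$,
\begin{equation}\label{eq:rec}
(\ell,t)\ \Longrightarrow\ \bigl(W_0\ell,\ CW_0^{-1/d}t+CW_0(\beta\ell^{-\eps})^{1/d}\bigr).
\end{equation}

We need a starting point. By Berger's theorem, with probability tending to one every path from a given cube of side $c_J\ell$ to distance $\ell$ costs at least $c_J\ell$. Cut a path at successive displacements $\ell$ and use the BK inequality. This gives $\E e^{-C_JT_\ell(0,x)/\ell}\le C_Je^{-c|x|/\ell}$. Since $V\le4\ell^2T$, Jensen's inequality gives $Z_{\ell_1}(x;\tau,8\ell_1^2)\le2e^{-c_J|x|/\tau}$ with $\tau=C_J\ell_1$, for every large $\ell_1$.

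Fix a large $\ell_1$. Alternately double $\tau$ and $r$, using Jensen's inequality, and apply \eqref{eq:add}. The losses have a small sum, so $Z_\ell(x;C_J\ell,8\ell_1\ell)\le4$ for all $\ell=2^j\ell_1$. For large $j$, apply \eqref{eq:conc} with $\nu=0$ and small $\theta$, followed by \eqref{eq:add}. This gives $(r',t)$ with $t$ an arbitrarily small constant.

Fix $W_0$ with $CW_0^{-1/d}\le\frac12W_0^{-\eps/d}$. Iterating \eqref{eq:rec} gives $(\ell,C(\beta\ell^{-\eps})^{1/d})$ eventually, along a geometric sequence of levels. One more step, with ratio $W_0^2$, shows that for a suitable $C_*$ and every large $\ell$
\begin{equation}\label{eq:Z}
Z_{2\ell}(x;\tau,r)\le4e^{-(\mu_\ell(x)-G_\ell(x))/\tau}\qquad\text{for some }\tau,r\in[\ell,C\ell].
\end{equation}
This implies (i). It also implies $\mu_{2\ell}\ge\mu_\ell^{t_\ell}$, which by Lemma \ref{le:geo}(e),(f) gives the first part of (iii).

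Put $h=\bar T_\ell(x)-\mu_\ell(x)+G_\ell(x)$. By \eqref{eq:Z}, a geodesic has $\E V\le C\ell(h+\ell)$. Use the second form of Marton's inequality, with $Q$ the law conditioned on $T_\ell(0,x)>\bar T_\ell(x)+h+u\ell$ and on the absence of slow vertices within distance $\ell^3$. This gives
\begin{equation}\label{eq:up}
\p\bigl(T_\ell(0,x)>\bar T_\ell(x)+h+u\ell\bigr)\le Ce^{-cu}\qquad(|x|\le\ell^{1.1}).
\end{equation}
The probability of a slow vertex is absorbed because only $u\le C_J\ell^{0.1}$ matters.

\paragraph{Step 4: Proof of (ii).}
Let $D_\ell=1+\sup\{(\bar T_\ell(x)-\mu_\ell(x))/\ell:G_\ell(x)\le\ell\}$. Then $D_\ell\le C_J\ell^\eps$, and $\bar T_\ell\le\mu_\ell+CD_\ell(\ell+G_\ell)$ by subadditivity. Suppose that $D_{\ell'}\le D(\ell/\ell')^{1/4}$ for $\sqrt\ell\le\ell'\le\ell$. We claim that, for fixed $\eta\le1$ and large $\ell$,
\begin{equation}\label{eq:alex}
\bar T_\ell\le\mu_\ell+6\eta G_\ell+(CD/\eta)^{C'}\ell .
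\end{equation}
We follow Alexander's convex hull method \cite{Al}, with a chaining argument to avoid a factor $\log\ell$. Use the frame of $(x,\eta t_\ell)$, in which $G_\ell\le C\eta^{-d}\cE$. Let $R$ denote quantities of the form $(CD/\eta)^C$.

Tile space by translates of $\ell\B/8$ and subdivide dyadically. For $p$ in the tile with centre $z$, let $p_j$ be the centre of its subtile of generation $j$, minus $2^{1-j}\ell\bar y$. Then $p_{j+1}-p_j\in2^{-j}\ell P$, and there are at most $C2^{jd}$ such steps. Apply \eqref{eq:up} at level $2^{-j}\ell$, together with \eqref{eq:levels}. Outside probability $Ce^{-cu}$ we get $T^\rho_\ell(p_j,p_{j+1})\le R2^{-j/2}\ell+u2^{-j}\ell$. Once $2^{-j}\ell$ reaches $\sqrt\ell$, go to $p$ along nearest-neighbour edges. A union bound gives
\[
\sup_pT_\ell^\rho(z-2\ell\bar y,p)\le(R+u)\ell
\]
outside probability $Ce^{-cu}$. The same holds for $\sup_pT^\rho_\ell(p,z+2\ell\bar y)$.

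By \eqref{eq:conc} with $\theta=c\eta^d$, we have $\E e^{-T^\rho_\ell(0,y)/\tau}\le Ce^{-\bar T^\rho_\ell(y)/2\tau}$ for some $\tau\asymp\eta^{-d}\ell$. Let $T^\rho_{z,z'}$ be the least tilted cost from the tile at $z$ to the tile at $z'$, and let $y=z'-z+4\ell\bar y$. Cauchy--Schwarz gives
\[
\E\exp\Bigl(-\frac{T^\rho_{z,z'}-\bar T_\ell^\rho(y)/4}{2\tau}\Bigr)\le C\exp\Bigl(\frac{R\ell-\cE(y)/4}{2\tau}\Bigr).
\]

Cut a geodesic from $0$ to $nx$ at its successive exits from translates of $M\ell\B$. Every piece but the last has $\cE(y)\ge cM\ell$. For a suitable $M$ of the form $R$, the right-hand side summed over such $y$ is at most $1/2$. By the BK inequality, $\frac14\sum\bar T^\rho_\ell(y_i)\le T^\rho_\ell(0,nx)+O(1)$ with probability at least $1/2$, uniformly in $n$. Also $T_\ell^\rho(0,nx)/n\to\cE(x)$, and $\sum y_i=n'x+O(1)$ with $n'\ge n$.

Let $n\to\infty$ and use Carath\'eodory's theorem. Every positive multiple $x'$ of $x$ can be written as $\sum_{i\le d+1}\lambda_iy_i$, with $\lambda_i\ge0$, $y_i\in CM\ell\B$ and $\sum\lambda_i\bar T^\rho_\ell(y_i)\le5\cE(x')$. Take $x'=x-C''M\ell\bar y$ with $C''$ large, or $x'=0$ if $x$ is shorter than $C''M\ell\bar y$. The remainder $x-\sum\lfloor\lambda_i\rfloor y_i$ then lies in $R\ell P$, and its tilted mean is at most $R\ell$. Since $\cE(x)\le\eta G_\ell(x)$, subadditivity gives \eqref{eq:alex}.

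It remains to bound $D_\ell$. Let $\zeta=\min(1/4,1/2C')$, and suppose that $\limsup D_L$ is large. Take near-maximizers of $L^\zeta D_L$ on growing intervals. This gives arbitrarily large $L$ with $D_L$ large and $D_{\ell'}\le2D_L(L/\ell')^\zeta$ for all large $\ell'\le L$. At $\ell=LD_L^{-2C'}$ we may then take $D=2D_L^2$. Since $\bar T_L\le\bar T_\ell$, \eqref{eq:alex} and \eqref{eq:levels} give $D_L\le C(\log D_L)^dD_L^{2C'\eps}$, which is a contradiction. Hence $D_\ell\le C$ eventually, and (ii) follows from \eqref{eq:up} and \eqref{eq:alex}.

\paragraph{Step 5: The lower bound in (iii).}
Use the frame of $(x,c_0t_\ell)$. By (ii), $\bar T^\rho_\ell\le2\cE+C_{c_0}\ell$. Let $w=W_1\ell$, $z_0=wx/2|x|$ and $x_1=2\iota w\bar y+z_0$. Consider the edges $(y,z)$ with $y\in\iota w(\bar y+\B/2)$ and $|z-z_0|\le c\iota w$. Their expected number is at least $c\iota^{2d}c_0^{-d}W_1^{-\eps}$. If this is at least one, then using such an edge whenever there is one gives
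\[
\bar T^\rho_w(x_1)\le C\iota w+C_{c_0}\ell-cw+o(w).
\]
Choose $\iota$, then $c_0$, then $W_1$, and finally $\eps$ with $W_1^\eps\le2$, so that the right-hand side is negative. Then $\mu_w(x_1)<\rho\cdot x_1$. Thus the dual ball of $\mu_w$ misses the boundary of $F_{c_0t_\ell}K$, so it is contained in this set. Iterate, and use Lemma \ref{le:geo}(e).

\paragraph{Step 6: Proof of (iv).}
For $R\ge t_\ell^{-1/3}$ use Lemma \ref{le:geo}(a). Otherwise fix a small $\theta$ and let $t=Rt_\ell/\theta$. By (iii) there is $\ell'\in[\sqrt\ell,\ell]$ with $\mu_{\ell'}-\mu_\ell\asymp g_t$. Put $h=g_t(x)$ and $x'=y+\theta x$. Then
\[
\mu_\ell(y)+\theta\mu_\ell(x)-\mu_\ell(x')\le RG_\ell(x)\le\theta h .
\]
Suppose that $g_t(y)\le\theta h$. The triangle inequality for $\mu_{\ell'}$ gives $g_t(x')\le C\theta h$, so $|I(x',C\theta h)|\le C(\theta h/t)^d$. But this tube contains $[0,y]+\theta I(x,h)$, whose volume is at least $c\theta^{d-1}(h/t)^d$ by \eqref{eq:sweep}. For small $\theta$ this is impossible. Hence $g_t(y)\ge\theta h\ge RG_\ell(x)$, and Lemma \ref{le:geo}(c) finishes the proof.\qed

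\section{Comparing metrics along geodesics}\label{sec:comp}

An isometry $\phi$ of $\R^d$ with linear part $R$ acts on edges by $(x,z)\mapsto(\phi x,Rz)$, and it preserves the law of $\Pi$. Let $T_\ell^\phi(p,p')$ be the distance from $\phi p$ to $\phi p'$ in the graph built from $\phi\Pi$. All these metrics can cross each edge at cost at most $C_J$. Given two isometries, consider the field
\begin{equation}\label{eq:X}
X_\ell=\frac{\frac12T_\ell^{\phi_1}+\frac12T_\ell^{\phi_2}+C_J}{T_\ell+1/m}-1 .
\end{equation}
It has the following properties, uniformly in the isometries.
\begin{enumerate}
\item[(X1)] $|X_\ell|\le C_J$.
\item[(X2)] If a $T_L$-geodesic from $p$ to $p'$ has $\ell$-stretches $(p_i,p_i')$, then $X_L(p,p')$ is at most the average of the $X_\ell(p_i,p_i')$ with weights proportional to $T_\ell(p_i,p_i')+1/m$.
\item[(X3)] $X_\ell$ depends only on the edges of length at most $\ell$. For $p,p',r$ as in Corollary \ref{co:use}(c), $X_\ell(p,p')$ agrees outside probability $Ce^{-cr/\ell}$ with a function of the edges within distance $Cr$ of $p$.
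\end{enumerate}

A large $q$ and a small $\alpha$, depending only on $d$, are fixed in Section \ref{sec:props}. Let $\omega(N)=\max(N^{-2\alpha},N)$. We write $X\preceq_\ell(M,b)$ if
\begin{equation}\label{eq:prec}
\p\Bigl(X_L(p,p+x)>M+u\,\omega(N_L(x))\,b\,(\ell/L)^\alpha\Bigr)\le u^{-q}
\end{equation}
for all $L\le\ell$, all $u\ge1$, and all $p,x$ with $N_L(x)\ge u^{-1/2}$. For the fields \eqref{eq:X} we always assume $M\ge-1$.

The first proposition says that such a bound persists at larger scales, while its fluctuating part decays.

\begin{proposition}\label{pr:pers}
If $\ell$ is large, $b\ge\ell^{-\alpha/2}$ and $X\preceq_\ell(M,b)$, then \eqref{eq:prec} holds with $(M+Cb,Cb)$ in place of $(M,b)$, for all $L,p,x$ and all $u\ge1$.
\end{proposition}

The second says that the bound improves if enough pairs do better. Call $\{X_\ell\le M'\}$ \textbf{$\xi$-abundant} if the following holds for every frame of $\mu_\ell$ with parameter $t_\ell$ and every unit cube. For $p$ uniform in the cube and $y$ uniform in $\ell P$,
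\[
\p\bigl(X_\ell(p,p+y)\le M'\text{ and }(p,p+y)\text{ is $\ell$-clean}\bigr)\ge\xi .
\]

\begin{proposition}\label{pr:impr}
There is $C_2$ such that the following holds for $\xi\le1/2$, for $\ell$ large depending on $\xi$, and for $\Gamma\ge\ell^{-\alpha/4}$. If $X\preceq_\ell(M,\xi^{C_2}\Gamma)$ and $\{X_\ell\le M-\Gamma\}$ is $\xi$-abundant, then
\[
X\preceq_L\bigl(M-\xi^{C_2}\Gamma,\ \Gamma(\xi^{-C_2}\ell/L)^\alpha\bigr)\qquad\text{for all }L\ge\ell .
\]
\end{proposition}

\section{The proof of Theorem \ref{th:reg}}\label{sec:reg}

For a small constant $\eta$ and a frame with parameter $t_\ell$, let $Y=\eta\ell(\bar y+\B/4)$ and $Y'=\eta\ell(\bar y+\B/2)$. Pairs with displacement in $Y'$ have $N_\ell\asymp1$ and are $\ell$-clean with probability at least $0.9$. For them, the additive constants in \eqref{eq:X} change $X_\ell$ by $O(1/\ell)$ with high probability, and we ignore this.

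Fix a small constant $\xi$ and put $c_1=\xi^{C_2}$. By the two propositions there is a constant $W_*$ such that $X\preceq_\ell(M,c_1\Gamma)$ implies
\begin{equation}\label{eq:step}
\begin{aligned}
&X\preceq_{W_*\ell}(M+Cc_1\Gamma,\ c_1\Gamma/2)&&\text{always,}\\
&X\preceq_{W_*\ell}(M-c_1\Gamma,\ c_1\Gamma/2)&&\text{if $\{X_\ell\le M-\Gamma\}$ is $\xi$-abundant.}
\end{aligned}
\end{equation}
Choose $\alpha_1\in(0,\alpha/12)$ with $W_*^{-3\alpha_1}\ge1-c_1/4$. We first show that translating the lattice hardly matters.

\begin{lemma}\label{le:shift}
Uniformly over translations $\phi$ and over pairs with $N_\ell$ in a compact subset of $(0,\infty)$, we have $|T_\ell^\phi/T_\ell-1|\le\ell^{-2\alpha_1}$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Take $\phi_1=\phi_2=\phi$. Since $\psi$ is odd, a point reflection exchanges $T$ and $T^\phi$. It maps the unordered pair $\{p,p+y\}$ to a pair with the same displacement. The joint law is $\Z^d$-periodic, so $T^\phi_\ell(p,p+y)\le T_\ell(p,p+y)$ has probability at least $1/2$ when $p$ is uniform in a unit cube. Hence $\{X_\ell\le3\Gamma\}$ is $\xi$-abundant.

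By (X1), $X\preceq_\ell(4\Gamma,c_1\Gamma)$ holds at a fixed large level with $\Gamma=C_J$. By \eqref{eq:step} it propagates, with $\Gamma$ multiplied by $W_*^{-3\alpha_1}$ at each step. Apply Proposition \ref{pr:pers}, and exchange the two metrics for the opposite bound.
\end{proof}

Let $R_\sigma$ be the rotation by the angle $\sigma$ in some two-dimensional plane. Let $X^\sigma$ be the field \eqref{eq:X} for isometries with linear parts $R_{\pm\sigma}$ and arbitrary translation parts. By Lemma \ref{le:geo}(a), $R_\sigma Y\subset Y'$ for $|\sigma|\le\delta_\ell:=ct_\ell^d$. Let $\cS(\ell,A,\Gamma)$ be the statement
\[
X^\sigma\preceq_\ell(A\sigma^2+4\Gamma,\ c_1\Gamma)\quad\text{for all }0<\sigma\le\delta_\ell\text{ and all translation parts.}
\]

\begin{lemma}\label{le:iter}
If $\Gamma\ge\ell^{-\alpha_1}$, then $\cS(\ell,A,\Gamma)$ implies $\cS(W_*\ell,\,A+C\Gamma\delta_\ell^{-2},\,W_*^{-\alpha_1}\Gamma)$.
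\end{lemma}

\begin{proof}
For $\sigma>\delta_\ell/2$ use the first line of \eqref{eq:step}. Now let $\sigma\le\delta_\ell/2$ and $y\in Y$, and put $f_j=T_\ell^{R_{j\sigma}}(0,y)$. Since $c_1$ is small, the hypothesis for the angle $2\sigma$ gives, with probability at least $0.9$,
\[
f_2+f_{-2}\le2(1+4A\sigma^2+8\Gamma)f_0 .
\]
If $f_{j+1}+f_{j-1}>2(1+k)f_j$ for each $j\in\{-1,0,1\}$, then $f_2+f_{-2}>(4(1+k)^2-2)f_0\ge2(1+4k)f_0$. So for one of these $j$,
\[
f_{j+1}+f_{j-1}\le2(1+A\sigma^2+2\Gamma)f_j .
\]
The triple $(f_{j-1},f_j,f_{j+1})$ has the law of $(f_{-1},f_0,f_1)$ with $y$ replaced by $R_{j\sigma}y\in Y'$. By Lemma \ref{le:shift}, changing the base point and the translation parts changes the ratio by $o(\Gamma)$ with high probability. Integrating over $y\in Y$ shows that $\{X^\sigma_\ell\le A\sigma^2+3\Gamma\}$ is $\xi$-abundant. Apply the second line of \eqref{eq:step}.
\end{proof}

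\begin{proof}[Proof of Theorem \ref{th:reg}]
By (X1), $\cS(\ell_0,0,C_J)$ holds for a large $\ell_0$. Let $\ell_j=W_*^j\ell_0$ and $\Gamma_j=C_JW_*^{-j\alpha_1}$. Since $\delta_\ell=c_J\ell^{-\eps}$, the series $\sum\Gamma_j\delta_{\ell_j}^{-2}$ converges when $2\eps<\alpha_1$. Lemma \ref{le:iter} therefore gives $A_\infty<\infty$, independent of the plane, such that
\begin{equation}\label{eq:global}
\cS(\ell_j,A_\infty,\Gamma_j)\text{ holds for all $j$, and }\Gamma_j=o(\delta_{\ell_j}^2).
\end{equation}

Take $\sigma=\delta_{\ell_j}$. Apply Proposition \ref{pr:pers} in a fixed direction, with $N_L(x)=1$ and $L\to\infty$. We obtain
\[
\mu(R_\sigma x)+\mu(R_{-\sigma}x)\le2(1+C_J\sigma^2)\mu(x)\qquad\text{for all }x .
\]
Letting $j\to\infty$, the distributional second derivative of $\mu$ along every great circle is at most $C_J$. As $\mu$ is convex and homogeneous, it is locally $C^{1,1}$ away from the origin.

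The map $v\mapsto\nabla\mu(v)/|\nabla\mu(v)|$ is thus Lipschitz from the sphere onto itself. Its Jacobian vanishes at almost every direction that is not curved. By the area formula, the image of the directions that are not curved is a null set. The remaining claims follow.
\end{proof}

\section{The proofs of Theorems \ref{th:law} and \ref{th:field}}\label{sec:law}

\subsection{The scaling window}

Fix a curved $v$. Let $\rho_0=\nabla\mu(v)$, and let $O$ be a rotation with $Oe_1=\rho_0/|\rho_0|$. Take one Poisson process with intensity $\frac12|z|^{-s}d\bp\,dz$. By the choice of $a_n$, its image under
\[
(\bp,z)\mapsto(\Psi_n\bp,\ a_nOz/|\rho_0|)
\]
has the law of $\Pi$. This is the coupling in Theorem \ref{th:field}. In rescaled coordinates the two ports of an edge are at distance $o(1)$, and crossing it contributes $\mp z_1+o(1)$ to $\cT^n$. Let $\cT^n_w$ be the field \eqref{eq:field} at level $\ell=wa_n/|\rho_0|$. We call $w$ the rescaled level.

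A sequence of data indexed by $n\to\infty$ is \textbf{admissible} if the rescaled points stay bounded, while rescaled levels, durations $\tau'-\tau$ and other positive parameters stay in compact subsets of $(0,\infty)$. \emph{In this section, an upper (lower) bound means a bound on the $\limsup$ ($\liminf$) along every admissible sequence.} The constants do not depend on the sequence.

Put $\varsigma=2\eps/(d+1)$. For $x=\Psi_n(\tau,\zeta)$ we have $(\mu(x)-\rho_0\cdot x)/a_n\to|\zeta|^2/2\tau$. So the tube $I(x,ha_n)$ of $\mu$ converges, in rescaled coordinates, to a convex set of volume $\asymp\tau(\tau h)^{(d-1)/2}$. This volume does not depend on the slope $\zeta/\tau$. By Lemma \ref{le:geo}(b), the function $g_{t_\ell}$ of $\mu$ is $\asymp a_n\tau w^{-\varsigma}$ at $x$. Proposition \ref{pr:trunc}, with $L=\infty$ in (iii), now gives
\begin{equation}\label{eq:win}
c_J\le\frac{N_\ell(x)}{\tau w^{-1-\varsigma}}\le C_J,\qquad
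\p\Bigl(\Bigl|\cT^n_w-\frac{|\zeta|^2}{2\tau}\Bigr|>C_J\tau w^{-\varsigma}+uw\Bigr)\le Ce^{-cu}.
\end{equation}

In the frame of $(x,t_\ell)$ for $\mu_\ell$, the set $C_J\ell P$ contains the middle part of such a tube with $\tau=w^{1+\varsigma}$ and $h=w$. The two volumes are comparable. Hence, up to factors $C_J$, the rescaled image of $\ell\B$ is the box
\begin{equation}\label{eq:box}
\{(\tau,\zeta):\ |\tau|\le w^{1+\varsigma},\ |\zeta-\tau\zeta_0|\le w^{1+\varsigma/2}\},
\end{equation}
where $\zeta_0$ is the slope of $x$. By Corollary \ref{co:use}(a),
\begin{equation}\label{eq:untr}
\p(\cT^n\ne\cT_w^n)\le C_J\tau w^{-1-\varsigma}.
\end{equation}
In particular $\cT^n-|\zeta|^2/2\tau$ is tight, uniformly in the slope.

A \textbf{window field} is a sequence of fields, defined on pairs of positive duration, that satisfies (X2) and (X3) for admissible data up to errors tending to zero in probability.

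\begin{lemma}\label{le:window}
Propositions \ref{pr:pers} and \ref{pr:impr} hold for window fields, with the same constants and with no lower bound on $b$, $\Gamma$, $M$ or the rescaled level.
\end{lemma}

This is checked at the end of Section \ref{sec:props}.

\subsection{The mean does not depend on the slope}

\begin{lemma}\label{le:slope}
If $x,x'$ are admissible displacements with $|x|=|x'|$, then
\[
(\bar T_\ell-\mu)(x)-(\bar T_\ell-\mu)(x')=o(a_n).
\]
\end{lemma}

\begin{proof}
Consider rotations in planes that converge to a fixed plane containing $v$. Measure angles in units of $\sqrt{a_n/n}$, and $X^\sigma$ in units of $a_n/n$. Then $X^\sigma$ is a window field, and $R_\sigma$ acts asymptotically by translating the slope. The Taylor expansion gives a constant $Q$ such that
\[
\mu(R_\sigma x)+\mu(R_{-\sigma}x)=2\bigl(1+(Q\sigma^2+o(1))a_n/n\bigr)\mu(x).
\]
Let $A^*$ be the infimum of those $A$ for which $\p(X^\sigma_w>A\sigma^2)\to0$ for all admissible data. By \eqref{eq:global} and Proposition \ref{pr:pers}, $A^*\le A_\infty$. We claim that $A^*\le Q$.

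Suppose that $A^*=Q+3\eta_0$ with $\eta_0>0$. By tightness there is $\sigma_1\ge1$ with the following property. For angles $\sigma'\ge\sigma_1$ and durations in $[1,2]$, the untruncated field satisfies $X^{\sigma'}\le(Q+\eta_0)\sigma'^2$ with probability at least $1/2$.

Let $\sigma_0$ be small, let $\sigma\in[\sigma_0,1]$, and put $k=\lceil\sigma_1/\sigma\rceil$. A second difference with step $k\sigma$ is the sum, over $|j|<k$, of $k-|j|$ times the second difference with step $\sigma$ at $j\sigma$. So for some such $j$,
\[
\p\bigl(X^\sigma(p,p+R_{j\sigma}y)\le(Q+2\eta_0)\sigma^2\bigr)\ge1/(5k).
\]
Here translations do not matter, by Lemma \ref{le:shift} and \eqref{eq:untr}. At the rescaled level $w=\sigma_0^{-3}$, these pairs are clean for all three metrics except with probability $C_J\sigma_0^3\ll1/k$. If the slope of $y$ is within distance one of the slope of a frame, then their displacements lie in $\ell P$. Thus $\{X^\sigma_w\le(A^*-\eta_0)\sigma^2\}$ is $\sigma_0^C$-abundant.

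For every $A>A^*$ and $b>0$ we have $X^\sigma\preceq_w(A\sigma^2,b)$. Apply Proposition \ref{pr:impr} with $\Gamma=\eta_0\sigma^2$ and $A=A^*+\eta_1$, where $\eta_1=\sigma_0^{CC_2}\eta_0/2$. At a rescaled level $w'=\sigma_0^{-C'}$ we obtain
\[
X^\sigma\preceq_{w'}\bigl((A^*-\eta_1)\sigma^2,\ c_1\eta_1\sigma_0^2\bigr)\qquad(\sigma_0\le\sigma\le1).
\]
For $\sigma<\sigma_0$ we simply use $A\sigma^2\le(A^*-\eta_1)\sigma^2+2\eta_1\sigma_0^2$.

By \eqref{eq:box}, the inclusion $R_\sigma Y\subset Y'$ now holds for $|\sigma|\le\delta_w:=c_Jw^{-\varsigma/2}$. With this choice of $\delta$, the proof of Lemma \ref{le:iter} applies in the window for every $\Gamma>0$. We have just shown $\cS(w',A^*-\eta_1,\eta_1\sigma_0^2)$. Iterating the lemma increases the coefficient of $\sigma^2$ by at most $C_J\eta_1\sigma_0^{2-C'\varsigma}$ in total. Since $C'$ depends only on $d$, this is at most $\eta_1/2$ for small $\eps$ and small $\sigma_0$. Along the iteration, $\Gamma/\delta^2\to0$.

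Replacing $n$ by a constant multiple preserves admissibility and rescales the levels. Hence $\cS(w'',A^*-\eta_1/2,\iota\delta_{w''}^2)$ holds for every $w''>0$ and every $\iota>0$. Given any angle, choose $w''$ so small that $\delta_{w''}$ exceeds it. Apply Proposition \ref{pr:pers} and let $\iota\to0$. This gives $A^*\le A^*-\eta_1/2$, a contradiction. The claim follows.

By \eqref{eq:win} we may take expectations in the bound $X^\sigma\le Q\sigma^2+o(1)$. So every subsequential limit of $j\mapsto(\bar T_\ell-\mu)(R_{j\sigma}x)/a_n$ is a concave function on $\Z$. It is nonnegative, hence constant. Along a subsequence, take $R_\sigma x=x'$. If this rescaled angle tends to zero, compare both vectors with a third one.
\end{proof}

We record two consequences. First, $|x|/n=\tau+o(1)$. So the mean of $\cT^n_w-|\zeta|^2/2\tau$, averaged over an interval of durations at a fixed slope, is asymptotically independent of the slope and the base point.

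Second, take long durations and use the second part of Proposition \ref{pr:trunc}(ii). It shows that $(\mu_\ell-\mu)(x)/a_n$ is asymptotically $\tau$ times a number that does not depend on the slope. The tubes of $\mu_\ell$ and $\mu$ therefore have the same limits. Hence \emph{the constants in the first part of \eqref{eq:win} and in \eqref{eq:box} depend only on $d$}.

\subsection{Uniqueness of the limit}

\begin{proof}[Proof of Theorem \ref{th:field}]
Take two kernels, two curved directions and two sequences of values of $n$. Write $\cT$ and $\cT'$ for the two fields. By \eqref{eq:untr} it suffices to show that
\[
X_w(\bp,\bp')=\frac{\cT'_w(\bp,\bp')-\cT_w(\bp,\bp')}{\tau'-\tau}
\]
tends to zero in probability for each $w$. We may pass to subsequences.

We first check that $X$ is a window field for the first model. By symmetry, $-X$ is then one for the second. Property (X3) follows from Corollary \ref{co:use}(c). Indeed, both models assign the same rescaled time to an edge, and in a bounded rescaled region Euclidean distance is $n$ times the time difference, up to $o(n)$.

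For (X2), follow the long edges of a $\cT$-geodesic in the second model. Their number and positions are tight, as in the proof of Corollary \ref{co:use}(a), and crossing them costs the same up to $o(1)$. The endpoints $(\bp,\bp')$ of a stretch are replaced by points $(\tilde\bp,\tilde\bp')$ at distance $o(1)$. By the Mecke formula it suffices to prove that
\[
\cT'_w(\tilde\bp,\tilde\bp')\le\cT'_w(\bp,\bp')+o(1)
\]
in measure, with respect to $\p$ times Lebesgue measure in $\mathbf y=\bp'-\bp$.

Route the left-hand side through $\mathbf r=\bp+\iota\mathbf y$ and $\mathbf r'=\bp'-\iota\mathbf y$. Passages of duration of order $\iota$ tend to zero in $L^1$ as $\iota\to0$, by \eqref{eq:win} and by \eqref{eq:untr} at rescaled level $\sqrt\iota$. What remains is the nonnegative quantity
\[
\cT'_w(\bp,\mathbf r)+\cT'_w(\mathbf r,\mathbf r')+\cT'_w(\mathbf r',\bp')-\cT'_w(\bp,\bp').
\]
Up to short passages, its mean is the difference of a locally bounded function at $(1-2\iota)\mathbf y$ and at $\mathbf y$. Integrated against a continuous compactly supported function of $\mathbf y$, this tends to zero with $\iota$. So (X2) holds.

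Now suppose that, at a rescaled level $w$,
\begin{equation}\label{eq:two}
X\preceq_w(M,c_1^2\Gamma),\qquad-X\preceq_w(M',c_1^2\Gamma),\qquad M+M'=4\Gamma .
\end{equation}
Here $c_1=\xi^{C_2}$ for a sufficiently small constant $\xi$. Consider the pairs with duration in $[\eta w^{1+\varsigma},2\eta w^{1+\varsigma}]$ and slope within $w^{-\varsigma/2}$ of the slope of a frame, for a small constant $\eta$. In both models they have $N_\ell\asymp1$, fill a fraction at least $c$ of $\ell P$, and are clean with probability at least $0.9$.

Along a subsequence, the mean of $X_w$, averaged over these durations, converges to a number $\bar X$ that does not depend on slope or position. Suppose that $\bar X\le M-2\Gamma$. By \eqref{eq:two}, the negative part of $X_w+M'$ has mean at most $Cc_1^2\Gamma$. Markov's inequality then gives $X_w\le M-\Gamma$ with averaged probability at least $0.3$, so this event is $\xi$-abundant. Proposition \ref{pr:impr} lowers $M$ by $c_1\Gamma$, while Proposition \ref{pr:pers} raises $M'$ by only $Cc_1^2\Gamma$. If $\bar X>M-2\Gamma$, exchange the models. In both cases \eqref{eq:two} holds at level $W_2w$, for a constant $W_2$, with $\Gamma$ replaced by $(1-c_1/8)\Gamma$.

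Since $\varsigma\le\alpha$, \eqref{eq:win} implies \eqref{eq:two} at every level $w_0$, with $M=M'=2\Gamma$ and $\Gamma=C_Jw_0^{-\varsigma}$. Starting from $w_0=W_2^{-j}w$, we obtain \eqref{eq:two} at level $w$ with
\[
\Gamma=C_Jw^{-\varsigma}\bigl(W_2^\varsigma(1-c_1/8)\bigr)^j .
\]
For small $\eps$ this tends to zero as $j\to\infty$. By Proposition \ref{pr:pers}, $X_{w'}-M$ is of order $\Gamma\omega(N)$ in probability, uniformly in $w'\ge w$. But for pairs with $N\asymp1$, \eqref{eq:win} shows that $X_{w'}$ is of order $w'^{-\varsigma}$. Letting $w'\to\infty$ gives $|M|\le C\Gamma$. Hence $X_w\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:law}]
Take $\bp=(0,0)$ and $\bp'=(1,0)$ in Theorem \ref{th:field}. The upper tail follows from $\cT^n\le\cT_1^n$ and \eqref{eq:win}. For the lower tail, consider an edge $((\tau,\zeta),z)$ with $\tau\in[\frac13,\frac23]$, $|\zeta|^2\le u$ and $z_1\ge10u$. Such an edge exists with probability at least $cu^{(d-1)/2+d-s}$, and it is independent of $\cT^n_1$. By \eqref{eq:win}, using it gives $\cT^n<-2u$ with conditional probability at least $1/2$, for large $u$.
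\end{proof}

\section{Proofs of the Propositions}\label{sec:props}

We choose a small $\vartheta=\vartheta(d)$, then $q\gg1/\vartheta$, then $\alpha\ll\vartheta/q$, and we assume $\eps\le\vartheta$.

\subsection{The skeleton of a geodesic}

Let $L=\Lambda\ell$, where $\Lambda$ is large and $\Lambda\le\ell^{1/100}$. Suppose that
\begin{equation}\label{eq:range}
\Lambda^{-\vartheta}\le N_L(x)\le\Lambda^\vartheta .
\end{equation}
Put $\lambda=\log^2\Lambda$, $\nu=\mu_\ell$ and $G=G_\ell$. Write $A\lesssim B$ for $A\le\Lambda^{C\vartheta}B$. Here, and in the factors $\Lambda^C$ below, $C$ does not depend on $\vartheta$. We use the frame of $(x,\lambda^2t_\ell)$. Then $G\le\lambda^{-2}\cE$ and $L\lesssim G(x)\le\cE(x)\lesssim L$. By Proposition \ref{pr:trunc}(iv), for $R\ge1$,
\begin{equation}\label{eq:fat}
\cE(y)\le RL|y|/|x|\quad\Longrightarrow\quad G(y)\gtrsim R^{-3d}L|y|/|x| .
\end{equation}

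Let $\mathcal R=\Lambda^2\ell P$. Consider the points $p$ and $p+x$, and the ports of the edges with length in $(\ell,L]$. A \textbf{candidate} is a pair $(p_1,p_2)$ of these points, not belonging to one edge, such that $p_1-p$ and $y=p_2-p_1$ lie in $\mathcal R$. The candidates are independent of the graph of level $\ell$. By Lemma \ref{le:geo}(d),
\begin{equation}\label{eq:thin}
\p\bigl(\text{some candidate has }N_\ell(y)<\iota\text{ or }|y|<\iota|x|\bigr)\le\Lambda^C\iota^{1/d}.
\end{equation}

\begin{lemma}\label{le:skel}
Outside probability $e^{-c\lambda}$ there are at most $\Lambda^C$ candidates, and the following hold for all $w=2^j\ell\le L$ and for $w=L$.
\begin{enumerate}
\item[(a)] Every candidate whose edges are longer than $w$ satisfies $|T_w(p_1,p_2)-\nu(y)|\le\lambda^C(w+G(y))$. If $N_w(y)\ge\lambda$, it also satisfies $T_{Ww}(p_1,p_2)<T_w(p_1,p_2)$.
\item[(b)] Let $\gamma$ be a level-$L$ path from $p$ to $p+x$ of cost at most $T_\ell(p,p+x)$. Its edges longer than $\ell$ have their ports in $p+\mathcal R$. If $\gamma$ is self-avoiding, these edges have total length $\lesssim L$, and the displacements $y_i$ of its $w$-stretches satisfy $\sum\cE(y_i)\lesssim L$. In particular its stretches are candidates.
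\end{enumerate}
\end{lemma}

\begin{proof}
The count is a Poisson tail bound. Part (a) is a union bound, using Proposition \ref{pr:trunc}, \eqref{eq:levels} and Corollary \ref{co:use}(b).

In (b) we have $T^\rho(\gamma)\lesssim L$. By \eqref{eq:levels}, $\mu_L-G_L\ge\nu-\cE/2$. So by Proposition \ref{pr:trunc}(i), a port at $p+y$ with $y\notin\mathcal R$ lies on such a path with probability at most $Ce^{-c\cE(y)/L}$. Integrating over $y$ gives the first claim.

Next, sum $\exp(-C\sum\cE(\text{gaps})/\lambda^2w)$ over all sequences, started at $p$, of $k$ distinct oriented edges with lengths in $(w,2w]$. Since $|P|=(\lambda^2t_\ell)^{-d}$, the expectation is at most $e^{-2k}$ for a large $C$. So outside probability $Ce^{-\lambda}$, every such sequence has $kw\le C\lambda^{-2}\sum\cE(\text{gaps})+\lambda w$.

Let $S$ be the total length of the edges of $\gamma$ longer than $\ell$, and let $E=\sum\cE(y_i)$ over its $\ell$-stretches. Summing over $w$ gives
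\[
S\le C\lambda^{-3/2}(E+S)+C\lambda L .
\]
We may also assume that $T_\ell^\rho\ge\cE/2-\lambda\ell$ between all ports in $p+\mathcal R$. Then $T^\rho(\gamma)\ge E/2-C\lambda(S+\ell)$. Together these inequalities give $E,S\lesssim L$. For $w$-stretches the sum is at most $E+CS$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:pers}}

Call the initial level $\ell_0$. Put $b_L=C_0b(\ell_0/L)^\alpha$. Let $M_L=M$ for $L\le\ell_0$, and $M_L=M+C_3(b_{\ell_0/2}-b_L)$ for $L>\ell_0$. With $N=N_L(x)$, we prove by induction over the levels that
\begin{equation}\label{eq:claim}
\p\bigl(X_L(p,p+x)>M_L+h\bigr)\le u^{-q},\qquad h=u\,\omega(N)\,b_L .
\end{equation}
This is trivial for $u\le1$. By (X1) and the lower bound on $b$, we may assume that $L\ge\ell_0^{1/3}$ and $u\omega(N)\le L^\alpha$. Let $N_0(u)=c_4(\log2u)^{-C_4}$, with suitable constants.

\paragraph{Case 1: $N\le N_0(u)$.}
Cut a $T_L$-geodesic at level $\ell=L/W_3$, for a large constant $W_3$. By (X2) it suffices to bound the probability that some stretch has $X_\ell>M_\ell+h/2$. By \eqref{eq:levels}, $W_3^{3/4}N\le N_\ell(x)\le1$. So for the pair $(p,p+x)$ itself this probability is at most $(2W_3^{-\alpha/2})^qu^{-q}\le u^{-q}/4$.

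Use the frame of $(x,2t_L)$ for $\mu_L$, and let $k=C\log2u$. By Proposition \ref{pr:trunc}(i),(ii) and the Mecke formula, outside probability $u^{-q}/4$ all stretches start in $p+kLP$ and have displacement in $kLP$. Since $2\alpha q<1/d$, Lemma \ref{le:geo}(d) bounds the average of $\omega(N_\ell)^q$ over $kLP$ by $k^C$. The expected number of other offending pairs is thus at most $k^CN^{2\alpha q}u^{-q}\le u^{-q}/4$. This proves \eqref{eq:claim}.

\medskip
For $L\le\ell_0$ and $N>N_0(u)$, \eqref{eq:claim} is the hypothesis applied with $C_0u$ in place of $u$, if $C_0$ is large. Case 1 halves $h$ and increases $b_L$, so the recursion below $\ell_0$ terminates. From now on let $L>\ell_0$ and $N>N_0(u)$, and put $U=u\max(N,1)$.

\paragraph{Case 2: $U\ge U_0$, a large constant.}
Let $\Lambda=U^{1/\vartheta}$ and $\ell=L/\Lambda$. Then \eqref{eq:range} holds. Outside probability $2U^{-2q}$, Lemma \ref{le:skel} applies and every candidate has $N_\ell(y)\ge\Lambda^{-C}U^{-2dq}$. Since $|x|\ge cNL/t_L\gg\lambda^CL$, we also have $T_L(p,p+x)\ge c|x|$.

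By Lemma \ref{le:skel}, each $\ell$-stretch of a geodesic has $N_\ell(y)<\lambda$ and $\cE(y)\lesssim L$. By \eqref{eq:fat} this forces $|y|\le r:=\Lambda^{-1/(4d)}|x|$. Consider only the candidates with these properties. There are at most $\Lambda^C\le U^{q/10}$ of them, and each has $\omega(N_\ell(y))b_\ell\le U^{1/10}b_L$.

Call such a candidate \emph{bad} if $X_\ell>M_\ell+Ub_L/2$, and \emph{very bad} if $X_\ell>M_\ell+U^2b_L$. By induction these events have probabilities at most $U^{-0.8q}$ and $U^{-1.8q}$. By (X3), outside probability $CU^{-1.4q}$ no candidate is very bad and all bad ones lie in one ball of radius $Cr$. By Lemma \ref{le:skel}(a), the geodesic spends cost at most $Cr$ between its first and last port in this ball. Now (X2) gives
\[
X_L\le M_\ell+Ub_L/2+C\Lambda^{-1/(4d)}U^2b_L\le M_{L/2}+\tfrac34h .
\]
This proves \eqref{eq:claim}, even with $M_{L/2}$ in place of $M_L$.

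\paragraph{Case 3: $U<U_0$.}
Here $\omega(N)\le C$. Apply Case 2 with $u=U_0$. For large $C_3$ we have $M_L\ge M_{L/2}+CU_0b_L$, so \eqref{eq:claim} follows.\qed

\subsection{Proof of Proposition \ref{pr:impr}}

\begin{lemma}\label{le:force}
Let $\Lambda$ be large and fixed, and suppose that $\{X_\ell\le M'\}$ is $\Lambda^{-\vartheta}$-abundant. If $\ell$ is large and \eqref{eq:range} holds, then outside probability $C\Lambda^{-0.6}$ every $T_L$-geodesic from $p$ to $p+x$ has an $\ell$-stretch with $X_\ell\le M'$.
\end{lemma}

\begin{proof}
Choose dyadic multiples $w_0\asymp\Lambda^{C_5\vartheta}\ell$ and $w\asymp\Lambda^{C_5\vartheta}w_0$ of $\ell$, where $C_5$ is large and does not depend on $\vartheta$. Call the edges with length in $(w,2w]$ \emph{special}. The rest of the level-$L$ graph is the \emph{background}. Call two special edges a \emph{good pair} if they have ports $a$ and $a'$, one each, such that:
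\begin{enumerate}
\item[(G1)] $X_\ell(a,a')\le M'$;
\item[(G2)] every background path between the two edges of cost at most $T_\ell(a,a')+\ell$ joins $a$ to $a'$ and has no edge longer than $\ell$.
\end{enumerate}
If a good pair is consecutive among the special edges of a geodesic, then $(a,a')$ is one of its $\ell$-stretches. So it suffices to find such a pair.

\emph{A penalized distance.} Consider sequences of at most $k_*=\Lambda^{1.1}$ distinct oriented special edges within distance $\ell^2$ of $p$. Join them to each other, and to $p$ and $p+x$, by background geodesics. Let $\Phi_0$ be the least cost. Let $\Phi_1$ be the least value of the cost plus $\ell$ times the number of consecutive good pairs. If $\mathcal N$ is this number for a minimizer of $\Phi_1$, then $\Phi_1-\Phi_0\ge\ell\mathcal N$.

Deleting a block of edges from a sequence increases the penalty by at most $\ell$. With probability $1-o(1)$ there is no slow vertex nearby, and then removing a special edge increases $\Phi_i$ by at most $Cw$. In that case the Poincar\'e inequality gives
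\begin{equation}\label{eq:var}
\operatorname{Var}(\Phi_i\mid\text{background})\le Cw^2k_*\le\Lambda^{1.2}\ell^2 .
\end{equation}

We show below that, outside probability $C/\Lambda$, the following set has intensity measure at least $\Lambda^{0.9}$: the good pairs which, when added to the configuration, are consecutive in every minimizer of $\Phi_1$. The Mecke formula then gives $\E[\mathcal N\mid\text{background}]\ge c\Lambda^{0.9}$ outside probability $C/\Lambda$. By \eqref{eq:var} and Chebyshev's inequality, $\Phi_1>\Phi_0$ outside probability $C\Lambda^{-0.6}$. By Lemma \ref{le:skel}, every geodesic is among the competitors. So it contains a consecutive good pair, as required.

\emph{Many stretches of a minimizer have the right size.} Assume the conclusions of Lemma \ref{le:skel}. By \eqref{eq:thin}, assume also that all candidates have $|y|\ge\Lambda^{-C}|x|$. Note that $|x|/L\to\infty$.

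Let $\gamma$ be a minimizer of $\Phi_1$. Its cost is at most $T_\ell(p,p+x)$. A loop of $\gamma$ would contain a special edge and cost at most $\ell$. By Proposition \ref{pr:trunc}(i) and Corollary \ref{co:use}(a), such a loop through an edge in $p+\mathcal R$ has probability at most $e^{-c\lambda}+o(1)$. So we may assume that $\gamma$ is self-avoiding. It then has at most $k_*-2$ special edges.

The path $\gamma$ has $\lesssim L/w_0$ stretches at level $w_0$. They are background geodesics, so Lemma \ref{le:skel}(a) gives $G(y_i)\lesssim w_0$. From $\sum|y_i|\ge|x|/2$, $\sum\cE(y_i)\lesssim L$ and \eqref{eq:fat} we get $\sum G(y_i)\gtrsim L$. Hence $\gtrsim L/w_0$ of the stretches satisfy
\begin{equation}\label{eq:size}
w_0\lesssim G(y)\lesssim w_0,
\end{equation}
with exponents that do not depend on $C_5$.

A fraction $c/\log\Lambda$ of these have Euclidean lengths within a factor two of a common value $r$. Along $\gamma$, the coordinate $\rho\cdot(\text{position})$ of the ports increases by at least $cr$ on each of them, and never drops by more than $o(r)$. So we may keep a constant fraction that are $Cr$-separated. It now suffices to find, near each of them, a set of suitable pairs of measure at least $c\Lambda^{-\vartheta}(\ell/w)^{2s}$.

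\emph{Inserting a pair.} Fix a candidate $(p_1,p_2)$ satisfying \eqref{eq:size}. From now on use the frame of $(y,t_\ell)$. Write $y=k\ell\bar y$, so that $k\ge\Lambda^{2\vartheta}$ and $k\ell\lesssim w_0$. Let $z_0=\frac32wy/|y|$, which lies in $o(1)\ell\B$. For an integer $j\in[k/3,2k/3]$, choose uniformly
\[
a\in p_1+j\ell\bar y+\ell\B,\qquad a'\in a+\ell P,\qquad z,z'\text{ within distance $\ell$ of }z_0 .
\]
Let $e$ be the edge with vector $z$ that ends at $a$, and let $e'$ be the edge with vector $z'$ that starts at $a'$.

With probability at least $\Lambda^{-\vartheta}/2$, (G1) holds and (G2) holds even for all level-$L$ paths. Indeed, abundance takes care of the ports $a,a'$. The other three pairs of ports have displacements $y'\in C\ell P$ with $\nu(y')\ge\nu(a'-a)+cw$. Outside probability $\Lambda^{-2\vartheta}$ they are $w_0$-clean and, by Proposition \ref{pr:trunc}, at distance more than $T_\ell(a,a')+\ell$.

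By (X3) and Corollary \ref{co:use}(c), the outcomes for indices $j$ at least $C$ apart are independent, up to errors of probability $o(1)$. So outside probability $e^{-c\Lambda^\vartheta}+o(1)$ there is a $j$ for which a fraction $\Lambda^{-\vartheta}/4$ of the choices succeed. Outside probability $e^{-c\lambda}$, all but a negligible fraction of the choices also satisfy the bound of Proposition \ref{pr:trunc}(ii) with $u=\lambda$, between all consecutive points of
\[
p_1,\quad a-\psi(z),\quad a,\quad a',\quad a'+\psi(z'),\quad p_2 .
\]
A union bound covers all candidates. The successful pairs $(e,e')$ have intensity measure at least $c\Lambda^{-\vartheta}(\ell/w)^{2s}$.

Add such a pair next to a stretch of $\gamma$. The three connecting displacements lie in $Ck\ell P$. So the route from $p_1$ through $e$ and $e'$ to $p_2$ costs at most $\nu(y)-2\nu(z_0)+\lambda^Ck\ell$. The stretch costs at least $\nu(y)-\lambda^C(w_0+k\ell)$. For large $C_5$, therefore, $\Phi_1$ drops by at least $\frac32\nu(z_0)$.

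A sequence that uses only one of the new edges gains at most $\nu(z_0)+\lambda^C\ell$, because this edge can be bypassed. So every new minimizer uses both. If there were special edges between them, that part would cost more than $T_\ell(a,a')+\ell$. Going directly between $a$ and $a'$ would then lower the penalized cost. Hence $e$ and $e'$ are consecutive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:impr}]
Let $b=\xi^{C_2}\Gamma$. Let $\Lambda_1$ be a large fixed power of $1/\xi$, with $\Lambda_1^{-\vartheta}\le\xi$, and put $\ell'=\Lambda_1^2\ell$. Suppose that $\Lambda_1\ell\le L\le\ell'$ and $\Lambda_1^{-\vartheta}\le N_L(x)\le\Lambda_1^\vartheta$.

Use Proposition \ref{pr:pers}, \eqref{eq:thin} and Lemma \ref{le:skel}. Outside probability $C/\Lambda_1$, every $\ell$-stretch of a geodesic has $X_\ell\le M+\Lambda_1^Cb$, and has weight at least $\Lambda_1^{-C}$ in (X2). By Lemma \ref{le:force}, one of them has $X_\ell\le M-\Gamma$. So for $\Gamma'=\Lambda_1^{-C'}\Gamma$ and large $C_2$,
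\begin{equation}\label{eq:gain}
\p(X_L(p,p+x)>M-2\Gamma')\le\Lambda_1^{-1/2}.
\end{equation}

We claim that $X\preceq_{\ell'}(M-2\Gamma',b')$, where $b'=\Lambda_1^{-\alpha/2}\Gamma'$. Put $h=u\omega(N)b'(\ell'/L)^\alpha$. If $h\ge4\Gamma'$, the threshold $M-2\Gamma'+h$ is at least $M+h/2$. The bound then follows from Proposition \ref{pr:pers}, since $b\ll b'$. If $h<4\Gamma'$, then $u\omega(N)(\ell'/L)^\alpha\le\Lambda_1^\alpha$. Together with $N\ge u^{-1/2}$, this puts us in the range of \eqref{eq:gain}, and $\Lambda_1^{-1/2}\le u^{-q}$. This proves the claim.

Since $Cb'\le\Gamma'$, a last application of Proposition \ref{pr:pers} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:window}]
Property (X1) and the lower bounds on $b$, $\Gamma$ and $M$ served only to ensure that the levels are large, that $\Lambda\le\ell^{1/100}$, and that $|x|\gg\lambda^CL$. For admissible data, $u$, $\Lambda$ and all ratios of levels stay bounded as $n\to\infty$, so these conditions hold automatically. The induction for \eqref{eq:claim} terminates without (X1), as noted after Case 1.

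Every region used above is a bounded multiple of a set $\ell P$, and so is bounded in rescaled coordinates by \eqref{eq:box}. Within it, the pairs of duration less than $\iota$ have measure $O(\iota)$. Hence the hypotheses are needed only for admissible data, and Fatou's lemma carries them through the Mecke integrals. The errors in (X3) vanish in the limit. Each use of (X2) had a positive margin that does not depend on $n$, and this margin absorbs its error.
\end{proof}

\end{document}
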